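\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}

\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\isom}{\Isom(\HH^n)}

\title[Subgroups of type $FP$ in lattices]{Subgroups of type $FP$ which are not finitely presented in some lattices in $\Isom(\mathbb H^n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $n\ge 11$ every nonuniform arithmetic lattice in the isometry group of the hyperbolic $n$--space contains a subgroup which has type $FP$ but is not finitely presented. More generally, the Bestvina--Brady theorem for $2$--dimensional complexes has an analogue in each of these lattices. We also obtain such subgroups in word hyperbolic groups.
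\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that many lattices in $\isom$ are noncoherent in a way which homological finiteness conditions do not detect. A group is \emph{coherent} when all its finitely generated subgroups are finitely presented. Let $R$ be a nonzero commutative ring. A group $G$ has \emph{type $FP_k(R)$} if the trivial $RG$--module $R$ has a projective resolution which is finitely generated in degrees $\le k$. It has \emph{type $FP(R)$} if there is a resolution of finite length by finitely generated projective modules. We omit $R$ when $R=\Z$. Type $FP_1$ is equivalent to finite generation, and finitely presented groups have type $FP_2$. Bestvina and Brady \cite{BB} discovered that the converse of the last assertion fails, even for groups of type $FP$.

Kapovich, Potyagailo and Vinberg \cite{KPV} proved noncoherence of $O(f,\Z)$ for the rational forms $f$ of signature $(n,1)$, $n\ge4$, which represent $q_3$, where
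$$q_m=-x_0^2+x_1^2+\dots+x_m^2 .$$
This covers all nonuniform arithmetic lattices with $n\ge 6$. The work of Kapovich \cite{Ka}, together with Agol's virtual fibration theorem \cite{Ag2}, extended the result to all arithmetic lattices with $n\ge4$, $n\ne7$. The usual witness of noncoherence, going back to Bowditch and Mess \cite{BM}, is an amalgam of two surface groups over a free group of infinite rank. Such a group is not even of type $FP_2$. The obstruction to coherence coming from the second $L^2$--Betti number \cite{FLS} is homological as well. Real hyperbolic lattices are also known to contain finitely presented subgroups which fail higher finiteness conditions \cite{LMP}. However, we know of no discrete subgroup of $\isom$ which was previously shown to have type $FP_2$ without being finitely presented.

Our main result replaces ``finitely generated'' by the strongest of the above conditions:

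\begin{thmA}\label{A}
For $n\ge 11$ every nonuniform arithmetic lattice in $\isom$ contains a subgroup of type $FP$ which is not finitely presented.
\end{thmA}

\begin{cor}\label{nonar}
For each $n\ge12$ some nonuniform nonarithmetic lattices in $\isom$ contain such subgroups.
\end{cor}

Theorem \ref{A} is a special case of the following analogue of the theorem of Bestvina and Brady. Note that the lattice does not depend on the complex $L$.

\begin{thmA}\label{B}
Let $\Gamma\subset\isom$, $n\ge 11$, be a nonuniform arithmetic lattice and let $L$ be a finite nonempty simplicial complex of dimension $\le2$. Then $\Gamma$ contains a torsion-free subgroup $N$ such that, for all $R$ and $k$:
\begin{enumerate}
\item $N$ is finitely presented if and only if $L$ is simply connected;
\item $N$ has type $FP_k(R)$ if and only if $\widetilde H_j(L;R)=0$ for all $j<k$;
\item $N$ has type $FP(R)$ if and only if $L$ is $R$--acyclic.
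\end{enumerate}
\end{thmA}

Kropholler and Vigolo \cite{KV} found subgroups of word hyperbolic groups which have type $FP_2$ and are not finitely presented; see \cite{IMN} for a recent account of exotic subgroups of hyperbolic groups. In Section \ref{hyp} we apply Dehn filling to our examples and improve $FP_2$ to $FP$:

\begin{thmA}\label{C}
For every $L$ as above there is a torsion-free word hyperbolic group with a subgroup $N$ satisfying (1)--(3). In particular, some hyperbolic group contains a subgroup of type $FP$ which is not finitely presented.
\end{thmA}

For uniform lattices we obtain only a rational version of Theorem \ref{A}:

\begin{thmA}\label{D}
For $n\ge11$ every uniform arithmetic lattice of the simplest type in $\isom$ contains a subgroup of type $FP(\Q)$ which is not finitely presented.
\end{thmA}

We do not know the least possible dimension in Theorem \ref{A}, and the following remains open in the generality stated.

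\begin{ques}\label{Q}
Which lattices in $\isom$, $n\ge4$, contain a subgroup of type $FP$ which is not finitely presented?
\end{ques}

In Section \ref{unif} we show that the virtual fibration conjecture in dimension $5$ would give the full Theorem \ref{B} for the lattices of Theorem \ref{D}.

The groups of \cite{BB} live in right-angled Artin groups, which are built from tori of dimensions $1,2,3$, one for each simplex of $L$. These Artin groups contain $F_2\times\Z$ in the cases of interest, so they are not discrete subgroups of $\isom$. We replace the tori by totally geodesic submanifolds of dimensions $1,3,5$, all of which fiber over the circle. For the triangles we use the fibered $5$--manifold of Italiano, Martelli and Migliorini \cite{IMM}. As in \cite{KPV}, the submanifolds are obtained from a single model by rational isometries.

\section{Preliminaries}

\subsection{Arithmetic groups}\label{ar}

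For a form $f$ of signature $(n,1)$ we use the hyperboloid model of $\HH^n$ and write $O'(f,\cdot)$ for the subgroup of the orthogonal group which preserves it. Up to conjugation, a nonuniform arithmetic lattice is commensurable to $O'(f,\Z)$ with $f$ rational, and it is commensurated by $O'(f,\Q)$. The lattice $O'(f,\Z)$ is uniform exactly when $f$ is anisotropic. A rational form of signature $(n,1)$ represents every rational form of signature $(m,1)$ with $m\le n-3$; see \cite[Proposition 2.3]{KPV}.

Let $\Lambda$ be a lattice commensurable to $O'(q_5,\Z)$. It is commensurable to the reflection group of a right-angled polyhedron of finite volume \cite{PV}, and this has three consequences:
\begin{enumerate}
\item[(i)] every convex cocompact subgroup of $\Lambda$ is separable, that is, it is an intersection of finite index subgroups \cite{ALR}, \cite[Theorem C]{KPV};
\item[(ii)] every convex cocompact subgroup of $\Lambda$ is a retract of a finite index subgroup \cite{LR}, \cite{BHW};
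\item[(iii)] $\Lambda$, and hence each of its subgroups, is virtually RFRS \cite[Theorem 2.2]{Ag1}.
\end{enumerate}
The condition RFRS enters only as the hypothesis of Theorem \ref{agol}.

\subsection{Fibered classes}

Let $M$ be a compact manifold. We call a class in $H^1(M;\R)$ \emph{fibered} if it is represented by a closed $1$--form which has no zeros and whose restriction to $\partial M$ has no zeros. Fibered classes form an open cone, and they remain fibered in finite covers. By \cite{Ti}, an integral fibered class is induced by a fibration over the circle. So if $M$ is aspherical, the kernel of such a class on $\pi_1(M)$ has a finite classifying space.

For a torsion-free lattice we apply this terminology to the quotient manifold with truncated cusps. In dimension $1$, fibered simply means nonzero. We will use two deep results.

\begin{thm}[\cite{IMM}]\label{imm}
Some torsion-free finite index subgroup of $O'(q_5,\Z)$ has a fibered class.
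\end{thm}

\begin{thm}[{\cite[Theorem 5.1]{Ag1}}]\label{agol}
Let $M$ be a closed hyperbolic $3$--manifold with virtually RFRS fundamental group and let $\varphi\in H^1(M;\Q)$. Then the pullback of $\varphi$ to some finite cover is a limit of fibered classes.
\end{thm}

\subsection{A construction of noncoherent groups}\label{nonco}

All our simplicial complexes are finite, and $\emptyset$ counts as a simplex. We write $\partial\sigma$ for the complex of proper faces of $\sigma$. A \emph{system of groups} over $L$ consists of groups $T_\sigma$, $\sigma\in L$, with $T_\emptyset=1$, and compatible inclusions $T_\tau\subset T_\sigma$ for $\tau\subset\sigma$. For a subcomplex $K\subset L$ let $G(K)$ be the colimit of the groups $T_\sigma$, $\sigma\in K$.

We call the system \emph{faithful} if $G(\partial\sigma)\to G(L)$ is injective for each $\sigma\neq\emptyset$. In this case, for every maximal simplex $\sigma\ne\emptyset$ of $K$ the pushout
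\begin{equation}\label{amalg}
G(K)=G(K\setminus\{\sigma\})*_{G(\partial\sigma)}T_\sigma
\end{equation}
is a genuine amalgam, since $G(\partial\sigma)\to G(L)$ factors through both factors. Hence all the groups $G(K)$ and $T_\sigma$ embed in $G(L)$.

The next theorem follows the approach to \cite{BB} through coset complexes; compare \cite{MMV}.

\begin{thm}\label{bb}
Consider a faithful system over a nonempty complex $L$ and a homomorphism $\varphi\colon G(L)\to\Z$ with kernel $N$. Suppose that for each $\sigma\ne\emptyset$ we have $\varphi(T_\sigma)\neq0$, and that $N\cap T_\sigma$ is finitely generated and has type $FP_k(R)$ for all $k$. Then:
\begin{enumerate}
\item[(a)] $N$ has type $FP_k(R)$ if and only if $\widetilde H_j(L;R)=0$ for all $j<k$.
\item[(b)] If $N$ is finitely presented then $L$ is simply connected. The converse holds if all the groups $N\cap T_\sigma$ are finitely presented.
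\end{enumerate}
\end{thm}

A \emph{cell} of $K$ is a coset $gT_\sigma\subset G(K)$ together with its \emph{label} $\sigma\in K$. We order the cells by declaring $gT_\tau\le gT_\sigma$ for $\tau\subset\sigma$. Let $X(K)$ be the geometric realization of this poset. The cells with label $\emptyset$ are the elements $g\in G(K)$, and the link of each of them is the barycentric subdivision of $K$. Let $X(K)-g$ be the subcomplex spanned by the vertices other than $g$.

\begin{lem}\label{link}
For a faithful system, the inclusion of the link $K\to X(K)-1$ is a homotopy equivalence. Consequently, $X(K)$ is contractible.
\end{lem}

\begin{proof}
The second assertion follows from the first, since $X(K)$ is obtained from $X(K)-1$ by coning off the link. We use induction on the number of simplices. For $K=\{\emptyset\}$ both spaces are empty. Otherwise let $\sigma$ be a maximal simplex and set $K_1=K\setminus\{\sigma\}$, $K_0=\partial\sigma$.

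The cells whose label is not $\sigma$ span a disjoint union of copies of $X(K_1)$, indexed by $G(K)/G(K_1)$. A cell $gT_\sigma$ is maximal, and the cells below it span a disjoint union of copies of $X(K_0)$, indexed by $gT_\sigma/G(K_0)$. Thus $X(K)$ is a tree of spaces over the Bass--Serre tree of \eqref{amalg}. Its vertex spaces are copies of $X(K_1)$ and points, and its edge spaces are copies of $X(K_0)$. All of them are contractible by induction.

Deleting the vertex $1$ changes only the base copies of $X(K_1)$ and $X(K_0)$. The remaining branches of the tree are contractible and are attached along contractible subcomplexes. Hence the inclusion
$$(X(K_1)-1)\cup \operatorname{Cone}(X(K_0)-1)\subset X(K)-1$$
is a homotopy equivalence. By induction, so is the inclusion of $K=K_1\cup\operatorname{Cone}(K_0)$ into the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bb}]
Set $G=G(L)$ and $X=X(L)$. Let $X'$ be spanned by the cells with nonempty labels. Then $X$ is obtained from $X'$ by coning off the links $gL$ of the vertices $g\in G$. Let $X_t$ be the union of $X'$ and the cones with $|\varphi(g)|\le t$.

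The $G$--stabilizer of a simplex of $X'$ is conjugate to some $T_\sigma$ with $\sigma\ne\emptyset$, and $NT_\sigma$ has finite index in $G$. Hence $N$ acts cocompactly on $X'$ and on each $X_t$. Its simplex stabilizers are trivial or isomorphic to the groups $N\cap T_\sigma$.

(a) By Brown's criterion \cite[Theorem 2.2]{Br}, $N$ has type $FP_k(R)$ if and only if for every $j<k$ and every $t$ the map $\widetilde H_j(X_t;R)\to\widetilde H_j(X_s;R)$ is zero for large $s$. Since $X$ is contractible,
$$\widetilde H_j(X_t;R)\cong H_{j+1}(X,X_t;R)\cong\bigoplus_{|\varphi(g)|>t}\widetilde H_j(L;R),$$
and these maps are the projections. As $\varphi$ is unbounded, (a) follows.

(b) Suppose that $N$ is finitely presented. By (a), $L$ and $X'$ are connected. The lifts of the elements of $N$ to the universal cover of $X'$ form an extension
$$1\to\pi_1(X')\to E\to N\to1 .$$
The group $E$ acts cocompactly on a connected complex with finitely generated stabilizers, so it is finitely generated. Therefore $\pi_1(X')$ is the normal closure in $E$ of finitely many loops. These loops are contractible in some $X_t$. Since $X_t$ is $N$--invariant, all loops in $X'$ are contractible in $X_t$.

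Choose $g$ with $|\varphi(g)|>t$. Then $gL\subset X'\subset X_t\subset X-g$, and the composite inclusion is a homotopy equivalence by Lemma \ref{link}. Hence $\pi_1(L)=1$.

Conversely, if $L$ is simply connected then $X'$ is connected and $\pi_1(X')=\pi_1(X)=1$. A group acting cocompactly on a simply connected complex with finitely presented stabilizers is finitely presented \cite[Section 3]{Br}.
\end{proof}

\subsection{A combination theorem}

Let $\dim L\le2$. A \emph{configuration} over $L$ is a family of totally geodesic subspaces $H_\sigma\subset\HH^n$, $\sigma\in L$, such that $H_\emptyset$ is a point $o$ and
$$H_\sigma\cap H_\tau=H_{\sigma\cap\tau}.$$
Consider a system of subgroups $T_\sigma\subset\isom$ over $L$ such that $T_\sigma$ preserves $H_\sigma$. Each $G(K)$ then acts on $\HH^n$, possibly with a kernel.

Let $G$ be a group acting on $\HH^n$ and containing the groups $T_\tau$, $\tau\in K$. We say that $G$ is \emph{$r$--spaced over $K$} if for all $\tau,\tau'\in K$ and $g\in G$,
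$$d(H_\tau,gH_{\tau'})<r\quad\Longrightarrow\quad g\in T_\tau T_{\tau'} .$$
The \emph{system} is $r$--spaced if each $T_\sigma$ is $r$--spaced over the faces of $\sigma$. The following proposition is in the spirit of the combination theorem of Baker and Cooper \cite{BC}.

\begin{prop}\label{comb}
For each configuration there is a constant $A\ge1$ with the following property. If $r\ge1$ and the system is $A(r+2)$--spaced, then for every subcomplex $K$:
\begin{enumerate}
\item[(a)] $G(K)\to\isom$ is injective; in particular, the system is faithful;
\item[(b)] $G(K)$ is $r$--spaced over $K$;
\item[(c)] the union $Y(K)$ of the subspaces $gH_\sigma$, $g\in G(K)$, $\sigma\in K$, is $A$--quasiconvex.
\end{enumerate}
\end{prop}

\begin{proof}
There is a constant $a\ge0$ such that
\begin{equation}\label{angle}
d(x,H_{\sigma\cap\tau})\le\max\{d(x,H_\sigma),d(x,H_\tau)\}+a
\end{equation}
for all $x,\sigma,\tau$. Indeed, $\sinh d(x,H_\sigma)$ is the distance from the projection of $x$ to the Euclidean space $o^\perp$ to the linear subspace $T_oH_\sigma$. The distance to the intersection of two linear subspaces is at most a constant times the larger of the distances to them.

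Suppose that the system is $\rho$--spaced. To a cell $c=gT_\sigma$ of $K$ we attach the subspace $H(c)=gH_\sigma$. A \emph{string} is a sequence of cells $c_0,\dots,c_m$ in which consecutive cells are comparable, together with points $x_0,\dots,x_{m+1}$ such that $x_i,x_{i+1}\in H(c_i)$. Its \emph{path} is the broken geodesic $x_0x_1\dots x_{m+1}$, and its length is the length of the path. The groups $T_\sigma$ generate $G(K)$, so any two pairs $(c,x)$, $(c',x')$ with $x\in H(c)$, $x'\in H(c')$ are joined by a string.

\smallskip
\emph{Claim. If a string has length $<\rho-3a$, then all its cells contain a common element of $G(K)$.}
\smallskip

Let $\sigma_i$ be the label of $c_i$, let $\tau_i=\sigma_0\cap\dots\cap\sigma_i$, and let $\ell_i$ be the length of the path up to $x_{i}$. We show by induction on $i$ that there is $g$ with $c_j=gT_{\sigma_j}$ for $j\le i$ and
\begin{equation}\label{ind}
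d(x_{i+1},gH_{\tau_i})\le \ell_{i+1}+a(3-|\tau_i|),
\end{equation}
where $|\tau_i|$ is the number of vertices. This is clear for $i=0$. If $c_{i+1}\ge c_i$, then $c_{i+1}=gT_{\sigma_{i+1}}$ and $\tau_{i+1}=\tau_i$, so we keep the same $g$.

If $c_{i+1}\le c_i$, then $c_{i+1}=g\gamma T_{\sigma_{i+1}}$ with $\gamma\in T_{\sigma_i}$. The point $g^{-1}x_{i+1}$ lies on $\gamma H_{\sigma_{i+1}}$, and by \eqref{ind} its distance to $H_{\tau_i}$ is less than $\rho$. Hence $\gamma\in\gamma'T_{\sigma_{i+1}}$ for some $\gamma'\in T_{\tau_i}$. Replace $g$ by $g\gamma'$. This changes neither $gH_{\tau_i}$ nor the cosets $gT_{\sigma_j}$, $j\le i$, and now $c_{i+1}=gT_{\sigma_{i+1}}$. If $\tau_{i+1}\neq\tau_i$, then by \eqref{angle} the distance from $x_{i+1}$ to $gH_{\tau_{i+1}}$ exceeds its distance to $gH_{\tau_i}$ by at most $a$. In all cases \eqref{ind} for $i+1$ follows from the triangle inequality. The claim is proved.

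Now join $(c,x)$ to $(c',x')$ by a string whose length is within $1$ of the infimum. Consider a subpath of length $\ell<\rho-3a$ with endpoints $y,y'$. By the claim, its first and last cells have the form $gT_\sigma$ and $gT_\tau$. By \eqref{angle} there is a point $z\in gH_{\sigma\cap\tau}$ with $d(y,z)\le d(y,y')+a$. We may replace the subpath by $yzy'$, using the cells $gT_\sigma\ge gT_{\sigma\cap\tau}\le gT_\tau$. Therefore
$$\ell\le 3d(y,y')+2a+1 .$$
By the local-to-global principle for quasigeodesics and the Morse lemma \cite[Chapter 3]{CDP}, there is $A\ge 3a+1$, depending only on $a$, with the following property. If $\rho\ge A$, then the whole path has length at most $A\,d(x,x')+A$ and lies within Hausdorff distance $A$ of the segment $[x,x']$. This proves (c).

Let $\rho=A(r+2)$. If $d(H_\tau,gH_{\tau'})<r$, then the cells $T_\tau$ and $gT_{\tau'}$ belong to a string of length $<Ar+A\le\rho-3a$. By the claim they intersect, that is, $g\in T_\tau T_{\tau'}$. This proves (b). Taking $\tau=\tau'=\emptyset$ we see that only the identity of $G(K)$ fixes $o$, which gives (a).
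\end{proof}

If $G(K)$ is discrete and each $H_\sigma/T_\sigma$, $\sigma\in K$, is compact, then $G(K)$ acts cocompactly on $Y(K)$. So by (c) it is convex cocompact.

\section{Construction of subgroups of arithmetic lattices}\label{main}

Let $n\ge11$ and let $\Gamma$ be commensurable to $O'(f,\Z)$, where $f$ is a rational form of signature $(n,1)$ on $V=\Q^{n+1}$. After a barycentric subdivision we may color the vertices of $L$ by the elements of $\Delta=\{1,2,3\}$ so that adjacent vertices have different colors. Let $c(\sigma)\subset\Delta$ be the set of colors of $\sigma$. We regard $\Delta$ as a $2$--simplex whose faces are the subsets $c\subset\Delta$.

\subsection{The model}

By Section \ref{ar}, $V$ contains pairwise orthogonal vectors $e_0,e_1,e_2,e_3,p_1,p_2,p_3$ with
$$f(e_0)=-7,\quad f(e_1)=f(e_2)=f(e_3)=1,\quad f(p_1)=f(p_2)=2,\quad f(p_3)=62 .$$
For $c\subset\Delta$ set
$$W_c=\Big\{te_0+\sum_{i\in c}(a_ie_i+b_ip_i)\ :\ \sum_{i\in c}b_i=0\Big\},\qquad H_c=\HH^n\cap (W_c\otimes\R).$$
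The subspaces $H_c$ form a configuration over $\Delta$. They have dimensions $0,1,3,5$ for $|c|=0,1,2,3$.

The numbers were chosen for two reasons. First, $f(p_i-p_j)$ equals $4$ or $64$ for $i\ne j$. So for $|c|=2$ the form $f|W_c$ is equivalent to $\langle-7,1,1,1\rangle$. It is anisotropic, because $7$ is not a sum of three rational squares. Second, the vector $p_1+p_2-2p_3$ is orthogonal to $p_1-p_2$, and the value of $f$ on it is $252=7\cdot6^2$. Hence
$$f|W_\Delta\cong\langle-7,1,1,1,1,7\rangle\cong q_5 ,$$
since $\langle-7,7\rangle\cong\langle-1,1\rangle$.

Let $O_c\subset O'(f,\Q)$ be the subgroup acting trivially on $W_c^\perp$. If $\Lambda$ is a finite index subgroup of $\Gamma\cap O_\Delta$, then $\Lambda_c:=\Lambda\cap O_c$ is a lattice in $\Isom(H_c)$. It is uniform for $c\ne\Delta$. The lattice $\Lambda=\Lambda_\Delta$ is identified with a group commensurable to $O'(q_5,\Z)$.

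\subsection{The configuration}

Since $n\ge11$, there is an orthogonal decomposition
$$V=\Q e_0\oplus E_1\oplus E_2\oplus E_3,\qquad e_i,p_i\in E_i,\quad\dim E_1\ge3,\quad\dim E_2,\dim E_3\ge4 .$$
For each vertex $v$ of $L$ of color $i$ we will choose a rational rotation $g_v\in SO(E_i)$, extended by the identity on $E_i^\perp$. For $\sigma\in L$ set
$$g_\sigma=\prod_{v\in\sigma}g_v,\qquad H_\sigma=g_\sigma H_{c(\sigma)} .$$

\begin{lem}\label{conf}
The rotations can be chosen so that the subspaces $H_\sigma$ form a configuration over $L$.
\end{lem}

\begin{proof}
For $v$ of color $i$ write $e_v=g_ve_i$ and $p_v=g_vp_i$. For distinct vertices $v,w$ of the same color $i$ we require the following vectors to be linearly independent:
$$e_v,\ e_w,\ p_v-p_w\quad\text{if } i=1;\qquad e_v,\ e_w,\ p_v,\ p_w\quad\text{if }i=2,3 .$$
These are Zariski open conditions, and each can be satisfied over $\R$. For $i=2,3$, rotate the plane of $e_i,p_i$ to an orthogonal plane. For $i=1$, exchange $e_1$ with a unit vector orthogonal to $e_1,p_1$ and send $p_1$ to $-p_1$. The groups $SO(E_i)$ are connected, and their rational points are dense by the Cayley transform. So all the conditions can be met simultaneously by rational rotations.

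The space $g_\sigma W_{c(\sigma)}$ consists of the vectors
$$te_0+\sum_{v\in\sigma}(a_ve_v+b_vp_v),\qquad \sum_{v\in\sigma} b_v=0 .$$
Suppose that a vector has such an expression both for $\sigma$ and for $\tau$, and compare the components in $E_2$ and $E_3$. At the vertices of colors $2$ and $3$, the coefficients agree on $\sigma\cap\tau$ and vanish elsewhere.

The same holds for color $1$. This is clear unless $\sigma$ and $\tau$ contain distinct vertices $v$, $w$ of color $1$. In that case the two relations $\sum b=0$ give $b_v=b_w$. Then $a_ve_v-a_we_w+b_v(p_v-p_w)=0$, so these coefficients vanish. Thus the vector lies in $g_{\sigma\cap\tau}W_{c(\sigma\cap\tau)}$. The opposite inclusion is obvious.
\end{proof}

\subsection{The groups}

\begin{lem}\label{class}
There are a torsion-free finite index subgroup $\Lambda\subset\Gamma\cap O_\Delta$ and a homomorphism $\varphi\colon\Lambda\to\Z$ such that $g_\sigma\Lambda g_\sigma^{-1}\subset\Gamma$ for all $\sigma\in L$, and $\varphi|\Lambda_c$ is fibered for all $c\ne\emptyset$.
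\end{lem}

\begin{proof}
The elements $g_\sigma$ commensurate $\Gamma$, so the first condition holds for all subgroups of some finite index subgroup. By Theorem \ref{imm} we can choose such a $\Lambda$ with a fibered class $\varphi\in H^1(\Lambda;\Q)$. We treat the six nonempty proper faces $c$ one after another.

Given $c$, there is a finite index subgroup $B\subset\Lambda_c$ such that $\varphi|B$ is a limit of fibered classes. This is trivial if $|c|=1$. If $|c|=2$, it follows from (iii) and Theorem \ref{agol}. By (ii) there is a retraction $\mathrm{ret}\colon\Lambda'\to B$, where $\Lambda'$ has finite index in $\Lambda$. Its kernel meets $\Lambda'_c$ in a finite, hence trivial, group. So $\Lambda'_c=B$.

Choose a rational fibered class $\psi$ on $B$ close to $\varphi|B$, and replace $(\Lambda,\varphi)$ by
$$\big(\Lambda',\ \varphi+\mathrm{ret}^*(\psi-\varphi|B)\big).$$
The new class restricts to $\psi$ on $\Lambda'_c$. By openness, it is still fibered on $\Lambda'$ and on the faces treated earlier. After the last step we clear denominators.
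\end{proof}

\begin{lem}\label{spaced}
For every $r\ge1$ there are finite index subgroups $T_c\subset\Lambda_c$ which form an $r$--spaced system over $\Delta$.
\end{lem}

\begin{proof}
We prove by induction on $m$ that, for every $r$, such a system exists over the faces with $|c|\le m$. The case $m=0$ is trivial. Let $A$ be the constant of Proposition \ref{comb} for the model, and take an $A(r+2)$--spaced system over the faces with $|c|<m$.

Let $|c|=m$. By Proposition \ref{comb}, the group $C=G(\partial c)$ is a convex cocompact subgroup of $\Lambda_c$, and it is $r$--spaced over $\partial c$. For $\tau,\tau'\in\partial c$ the quotients $H_\tau/T_\tau$ and $H_{\tau'}/T_{\tau'}$ are compact. Hence the elements $\gamma\in\Lambda_c$ with $d(H_\tau,\gamma H_{\tau'})<r$ form finitely many double cosets $T_\tau\gamma_jT_{\tau'}$.

By (i) there is a finite index subgroup $T_c\subset\Lambda_c$ which contains $C$ and contains no $\gamma_j\notin C$, for any $\tau,\tau'$. If now $\gamma\in T_c$ and $d(H_\tau,\gamma H_{\tau'})<r$, then $\gamma\in C$, and therefore $\gamma\in T_\tau T_{\tau'}$. When $\tau$ or $\tau'$ equals $c$, there is nothing to check.
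\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $A$ be a constant of Proposition \ref{comb} which serves both for the model and for the configuration of Lemma \ref{conf}. Take the groups $T_c$ of Lemma \ref{spaced} for $r=3A$, and set
$$T_\sigma=g_\sigma T_{c(\sigma)}g_\sigma^{-1}\subset\Gamma .$$
If $\tau\subset\sigma$, then $g_\tau^{-1}g_\sigma$ is a product of rotations of the spaces $E_j$ with $j\notin c(\tau)$. It fixes $W_{c(\tau)}$ pointwise and commutes with $O_{c(\tau)}$. Hence $H_\tau=g_\sigma H_{c(\tau)}$ and $T_\tau=g_\sigma T_{c(\tau)}g_\sigma^{-1}$.

So the groups $T_\sigma$ form a system over $L$, and over the faces of each simplex this system is conjugate to a part of the model. In particular it is $3A$--spaced. By Proposition \ref{comb} it is faithful and $G(L)$ embeds in $\Gamma$. By \eqref{amalg}, $G(L)$ is torsion-free.

The isomorphisms $T_\sigma\to T_{c(\sigma)}$, $\gamma\mapsto g_\sigma^{-1}\gamma g_\sigma$, agree on faces. They define a \emph{folding} homomorphism $\pi\colon G(L)\to T_\Delta$. Set
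$$N=\ker(\varphi\circ\pi).$$
For $\sigma\ne\emptyset$ the class $\varphi\circ\pi$ is fibered on $T_\sigma$. Thus it is nonzero there, and $N\cap T_\sigma$ has a finite classifying space. Theorem \ref{bb} now gives (1) and (2). Since $N$ is discrete and torsion-free, it has finite cohomological dimension. So it has type $FP(R)$ exactly when it has type $FP_k(R)$ for all $k$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $L$ be a triangulation of the presentation complex of the binary icosahedral group
$$\langle x,y\mid x^5=(xy)^2,\ y^3=(xy)^2\rangle .$$
This group is perfect and nontrivial, and $\chi(L)=1$. Hence $L$ is acyclic but not simply connected, and Theorem \ref{B} applies.
\end{proof}

\section{Nonarithmetic lattices and hyperbolic groups}\label{hyp}

\begin{proof}[Proof of Corollary \ref{nonar}]
The construction of Gromov and Piatetski-Shapiro \cite{GP} gives nonuniform nonarithmetic lattices in $\isom$ which contain a finite index subgroup of $O'(q_{n-1},\Z)$; see \cite[Section 4]{KPV}. Apply Theorem \ref{A} to this subgroup.
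\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We keep the notation of the proof of Theorem \ref{B}. Write $T=T_\Delta$ and $C=G(\partial\Delta)\subset T$. We will fill the cusps of $T$ along the fibers of $\varphi$, as in \cite[Section 3]{IMM}, without affecting $C$.

The subgroup $C$ is malnormal in $T$. Indeed, the axis of a nontrivial element of $C\cap\gamma C\gamma^{-1}$ lies in the $A$--neighborhoods of both $Y(\partial\Delta)$ and $\gamma Y(\partial\Delta)$. These two sets are then at distance at most $2A$. As $T$ is $3A$--spaced, this forces $\gamma\in C$. Since $C$ is also convex cocompact, $T$ is hyperbolic relative to its cusp subgroups together with $C$, by \cite[Theorem 1.5]{Os1}.

Choose a normal finite index subgroup $T_1\subset T$ whose parabolic elements are unipotent. Let $\overline T$ be the quotient of $T$ by the subgroup generated by the groups $P\cap T_1\cap\ker\varphi$, where $P$ runs over the maximal parabolic subgroups. The homomorphism $\varphi$ descends to $\overline T$. By residual finiteness we can take $T_1$ to avoid any given finite set of nontrivial elements. We can therefore arrange two properties.

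\smallskip
(1) By the Dehn filling theorem \cite[Theorem 1.1]{Os2}, applied with the trivial filling kernel in $C$, the group $C$ embeds in $\overline T$. Moreover $\overline T$ is hyperbolic relative to $C$ and the images of the cusp subgroups. These images are virtually cyclic, because the fibered class $\varphi$ is nonzero on each cusp. Hence $\overline T$ is hyperbolic, and its torsion-free subgroup $C$ is quasiconvex and malnormal.

(2) The linear $3$--tori defined by $\ker\varphi$ in the boundary of the truncated manifold $H_\Delta/T_1$ contain no closed geodesics of length $\le2\pi$. By \cite{FM}, the space obtained by coning off all these $3$--tori is aspherical. Its fundamental group is the image $\overline T_1$ of $T_1$ in $\overline T$. Up to homotopy, this space is a mapping torus of the finite complex obtained from the fiber by coning off each boundary component. Thus $\overline T_1$ is torsion-free and $\ker(\varphi|\overline T_1)$ has a finite classifying space.
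\smallskip

Now replace the group of every triangle of $L$ by a copy of $\overline T$, and let $\overline G$ be the colimit of the new system. As before, there is a folding homomorphism $\overline\pi\colon\overline G\to\overline T$. It maps each $G(\partial\sigma)$ injectively into $C$, so the new system is faithful. By (2), Theorem \ref{bb} applies to $\varphi\circ\overline\pi$.

The group $\overline G$ is the fundamental group of a star-shaped graph of groups. The central group is the convex cocompact group $G(L^{(1)})$, the other vertex groups are copies of $\overline T$, and the edge groups are copies of $C$. The edge groups are quasiconvex in the adjacent vertex groups. By malnormality, paths of length $3$ in the Bass--Serre tree have trivial stabilizers. So $\overline G$ is hyperbolic by the combination theorem of Bestvina and Feighn \cite{BF}.

Every nontrivial finite subgroup of $\overline G$ is conjugate into a copy of $\overline T$, on which $\overline\pi$ is injective. Hence $\overline\pi^{-1}(\overline T_1)$ is a torsion-free hyperbolic group of finite index in $\overline G$. Its intersection with $\ker(\varphi\circ\overline\pi)$ has finite cohomological dimension, and so it is the required subgroup $N$.
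\end{proof}

\section{Uniform lattices and the virtual fibration conjecture}\label{unif}

Let $n\ge11$ and let $\Gamma$ be a uniform arithmetic lattice of the simplest type. It is defined by a form $f$ of signature $(n,1)$ over a totally real field $F\ne\Q$, all of whose other conjugates are positive definite.

Most of Section \ref{main} carries over with $F$ in place of $\Q$. Take an orthogonal decomposition $Fe_0\oplus E_1\oplus E_2\oplus E_3$ with $f(e_0)<0$ and the same bounds on the dimensions. Choose any nonzero orthogonal vectors $e_i,p_i\in E_i$. All the lattices $\Lambda_c$ are now uniform, and (i)--(iii) hold for $\Lambda$ by Bergeron, Haglund and Wise \cite{BHW}. Lemmas \ref{conf} and \ref{spaced} need no change. The only missing ingredient is Theorem \ref{imm}. Hence we obtain:

\medskip
{\sl If every closed arithmetic hyperbolic $5$--manifold of the simplest type has a finite cover which fibers over the circle, then Theorem \ref{B} holds for all arithmetic lattices of the simplest type in $\isom$, $n\ge11$.}
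\medskip

We are not able to prove this hypothesis, but its rational counterpart is known.

\begin{proof}[Proof of Theorem \ref{D}]
By a theorem of Fisher \cite[Proposition 7.7]{Fi}, after passing to a finite index subgroup there is a nonzero homomorphism $\varphi\colon\Lambda\to\Z$ whose kernel has type $FP(\Q)$. This property is inherited by finite index subgroups. It is also open among rational classes. Indeed, it says that $\pm\varphi$ lie in the fifth Bieri--Renz invariant of $\Lambda$ over $\Q$, which is an open set \cite{BR}, \cite[Sections 5 and 6]{Fi}.

The proof of Lemma \ref{class} used only these two facts about the class on $\Lambda$. So we may assume in addition that $\varphi|\Lambda_c$ is fibered for $|c|=1,2$. Define $N$ as in the proof of Theorem \ref{B}, with $L$ acyclic and not simply connected. The groups $N\cap T_\sigma$ have type $FP(\Q)$, and in particular they are finitely generated. By Theorem \ref{bb} with $R=\Q$, the group $N$ has type $FP(\Q)$ and is not finitely presented.
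\end{proof}

In view of the conditional statement above, we expect that the answer to Question \ref{Q} includes all arithmetic lattices of the simplest type with $n\ge11$.

\end{document}
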